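# A positive path rule for branching to symmetric subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected complex semisimple group and $K$ the fixed group of an involution. We give one cancellation-free rule for the restriction of every irreducible $G$-module $V(\lambda)$ to $K$, valid for all symmetric pairs, including those of types $E_7$ and $E_8$. The multiplicities count broken lines that start at $\lambda+\rho$, stay in the dominant chamber, and fold on affine root hyperplanes according to the combinatorics of $K$-orbits on the flag variety. The same rule gives the $K$-types in the lowest Hodge piece of every irreducible Harish-Chandra module with rational infinitesimal character.

## 1. Introduction

Littelmann's path model [Li] gives positive branching rules, uniform in the root system, for Levi subgroups and for diagonal subgroups. Naito and Sagaki [NS] conjectured a path rule for the non-Levi pair $SL_{2n}\supset Sp_{2n}$. It was proved by Schumann and Torres [ST], and again by Naito, Suzuki and Watanabe [NSW]. The latter authors ask how far the Levi rule generalizes, and they expect similar results for other symmetric pairs.

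**Previous results.**

- For classical pairs there are tableau rules, obtained family by family. See [HTW] for the stable range, and [Su, Kw, JK, Fr, Wa, Az] beyond it.
- Fei [Fe] recently gave polyhedral rules for several pairs. The symmetric ones include $E_6\supset F_4$, $F_4\supset B_4$, and $SL_{2n}\supset Sp_{2n}$ for $n\le5$.
- For an arbitrary symmetric pair there is the alternating sum coming from Weyl's character formula. Kostant [Ko] describes the multiplicity spaces by linear equations, and Paradan [Pa] gives a localization formula indexed by $K$-orbits. None of these counts a set.

To my knowledge, no positive rule was known that covers all symmetric pairs, nor any for the individual pairs $E_6\supset C_4$, $E_7\supset A_7$ or $E_8\supset D_8$.

**New results.** Section 2 defines a finite set $\mathcal P(\lambda)$ of paths, and a weight $\mu(p)$ of $K$ for each path $p$. The definition uses only the root system and the finite graph of $K$-orbits on the flag variety. It involves no signs.

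**Theorem A.** *For every involution of $G$, every dominant weight $\lambda$ of $G$ and every dominant weight $\mu$ of $K$,*
$$[V(\lambda):V_K(\mu)]=\#\{p\in\mathcal P(\lambda):\mu(p)=\mu\}.$$

This is a special case of Theorem B in §4.1, which computes the lowest piece of the Hodge filtration of an irreducible $(\mathfrak g,K)$-module. The set $\mathcal P(\lambda)$ depends on tie-breaking choices, and the theorem holds for all of them. The paths are not Littelmann paths, and no crystal structure is claimed.

**Method and credit.** Deforming a representation to tempered ones across reducibility walls is the idea behind the unitarity algorithm [ALTV]. Its Hodge-theoretic version is due to Adams–Trapa–Vogan [ATV] and Davis–Vilonen [DV1, DV2]. Those algorithms use Kazhdan–Lusztig–Vogan polynomials and involve cancellation.

The new point is that on the *lowest* Hodge piece, wall-crossing is given by an elementary positive recursion (Proposition 4). A finite-dimensional module equals its lowest Hodge piece, so a branching rule follows. The rank-one calculations of §4.2 follow Lusztig–Vogan [LV] and their Hodge refinement in [DV1]. Lemmas 6 and 8 are close to results of [DV1, DV2], and we prove them directly.

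## 2. The rule

### 2.1. Orbits

Let $\theta$ be an involution of $G$. The group $K=G^\theta$ is connected. Let $X$ be the flag variety, $H$ the abstract Cartan group, $P$ its weight lattice and $\Phi\supset\Phi^+$ the roots. The line bundles $L_\lambda$ are normalized by $H^0(X,L_\lambda)=V(\lambda)$, so Borel subgroups contain the negative roots. We use the same convention for a fixed pair $T_K\subset B_K$ in $K$. Write
$$v_\delta=\langle v,\delta^\vee\rangle .$$

We use the following standard facts [LV, RS]. The data are computed combinatorially in [AC].

There are finitely many $K$-orbits $O\subset X$. Each determines an involution $\theta_O$ of $(P,\Phi)$. The stabilizer of a point of $O$ maps onto $H^{\theta_O}$ with unipotent kernel. A root $\delta$ is *imaginary* if $\theta_O\delta=\delta$, *real* if $\theta_O\delta=-\delta$, and *complex* otherwise.

For a simple root $\alpha$, let $\pi_\alpha:X\to X_\alpha$ be the $\mathbb P^1$-fibration, and put $O(\alpha)=\pi_\alpha^{-1}\pi_\alpha(O)$.

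- If $\alpha$ is complex, then $O(\alpha)=O\sqcup s_\alpha O$ and $\theta_{s_\alpha O}=s_\alpha\theta_Os_\alpha$. The orbit $O$ is the larger of the two exactly when $\theta_O\alpha<0$. The smaller one meets each fibre in one point.
- If $\alpha$ is imaginary, it is either *compact*, meaning $O(\alpha)=O$, or *noncompact*. In the second case $O(\alpha)$ has a dense orbit $c_\alpha O$, whose involution is $s_\alpha\theta_O$.
- If $\alpha$ is real, then $O(\alpha)\setminus O$ meets each fibre in two points. It consists of the one or two orbits $O'$ with $c_\alpha O'=O$.

Put
$$\mathfrak a_O=\{v\in P_{\mathbb Q}:\theta_Ov=-v\},\qquad \operatorname{Inv}(O)=\{\delta>0:\theta_O\delta<0\},\qquad d_O=\rho-\theta_O\rho .$$
Then $(d_O)_\delta>0$ for $\delta\in\operatorname{Inv}(O)$. Let $\rho_O$ be half the sum of the positive real roots.

Call $O$ *basic* if $\operatorname{Inv}(O)$ contains no complex simple root. In that case let $J$ be the set of real simple roots. By Lemma 1 below, $O$ projects onto a closed $K$-orbit of $\theta$-stable parabolic subgroups of type $J$. Let $Q$ be the one containing $B_K$, and let $\sigma_O$ be the sum of the $T_K$-weights of $\mathfrak k/(\mathfrak k\cap\mathfrak q)$. A weight orthogonal to $J$ is a character of $Q$, so it restricts to $T_K$.

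### 2.2. Labels

A *label* is a pair $x=(O,\tau)$ with $\tau\in\mathfrak a_O/(1-\theta_O)P$. For a real root $\delta$, the number $\tau_\delta$ is well defined modulo $2$.

- A root $\delta$ is *integral* for $x$ if $\tau_\delta\in\mathbb Z$. Imaginary roots are always integral.
- A root $\delta\in\operatorname{Inv}(O)$ is *active* if it is complex and integral, or if it is real and $(\tau-\rho_O)_\delta$ is an odd integer.
- The label is *mild* if at most one positive real root is integral.
- A simple root $\alpha$ is a *descent* if it is compact imaginary, or complex with $\theta_O\alpha<0$, or real with $\tau_\alpha\in[0,1)+2\mathbb Z$. Otherwise it is an *ascent*.

For a non-imaginary simple root $\alpha$, put
$$s_\alpha x=(s_\alpha O,s_\alpha\tau)\quad(\alpha\text{ complex}),\qquad s_\alpha x=(O,s_\alpha\tau+\alpha)\quad(\alpha\text{ real}).$$
This operation is an involution. It preserves mildness and transforms $\tau-\rho_O$ by $s_\alpha$.

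Define an additive operator $D_\alpha$ on formal sums of labels:

| type of $\alpha$ for $x=(O,\tau)$ | $D_\alpha x$ |
|---|---|
| descent | $0$ |
| non-integral ascent | $s_\alpha x$ |
| integral complex ascent | $x+s_\alpha x$ |
| integral real ascent | $x$ |
| noncompact imaginary | $x$ plus the distinct labels among $(c_\alpha O,\tau)$, $(c_\alpha O,\tau+\alpha)$ |

The last row does not depend on the representative $\tau$, because $(1-s_\alpha\theta_O)\nu=(1-\theta_O)\nu+\nu_\alpha\alpha$.

### 2.3. Folding

For a mild label $x=(O,\tau)$, define a sum of labels $R(x)$ as follows.

**(R1)** If $x$ has a complex descent $\alpha$, then $R(x)=D_\alpha R(s_\alpha x)$.

Otherwise $O$ is basic. By Lemma 1, $\operatorname{Inv}(O)$ then consists of real roots, so there is at most one active root.

**(R2)** If there is no active root, then $R(x)=x$.

**(R3)** If the active root $\delta$ is simple, choose the representative $\tau$ with $\tau_\delta=0$. Then
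$$R(x)=x+\sum_{O':\,c_\delta O'=O}(O',\tau).$$

**(R4)** If the active root $\delta$ is not simple, choose a simple root $\alpha$ with $\delta_\alpha>0$. This root is real and non-integral. Put $R(x)=x$ if $\alpha$ is a descent, and $R(x)=s_\alpha R(s_\alpha x)$ if it is an ascent.

The recursion ends, since (R1) lowers $\dim O$ and (R4) lowers the height of $\delta$. All coefficients are nonnegative. Proposition 4 shows that $R(x)$ does not depend on the choices of $\alpha$.

### 2.4. Flats and cells

A *flat* is a pair $(O,\chi)$ with $\chi\in P/(1-\theta_O)P$. Its points are the elements of $\chi+\mathfrak a_O$, and its *centre* is $z=\frac12(\chi+\theta_O\chi)$. The label at a point $\gamma$ is $(O,\chi-\gamma)$.

A *parameter* is a pair $(x,\gamma)$ with $x=(O,\tau)$ and $\gamma+\tau\in P$. Thus a parameter is the same thing as a point of a flat.

A *wall* of a root $\delta\in\operatorname{Inv}(O)$ is a hyperplane $\{\gamma_\delta=n\}$ of the flat on which $\delta$ is active. The side $\gamma_\delta>n$, towards which $d_O$ points, is *above* the wall. The walls cut the flat into open *cells*. A *floor* of a cell $C$ is a closed facet whose wall $C$ lies above.

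For a parameter $(x,\gamma)$, let $C(x,\gamma)$ be the cell containing $\gamma-\varepsilon d_O$ for small $\varepsilon>0$.

Let $F$ be a floor and $\gamma\in F$. A point $\eta\in F$ is *generic near $\gamma$* if:

1. every coroot taking an integer value at $\eta$ is constant on $F$;
2. every hyperplane $\{v_\delta=n\}$, with $\delta\in\Phi$ and $n\in\mathbb Z$, that meets the segment $(\gamma,\eta]$ contains it.

To find such a point, move slightly from $\gamma$ in a generic direction inside $F$. If $\gamma$ satisfies condition 1, one may take $\eta=\gamma$.

By condition 1, $\eta$ lies on only one wall. Its label is mild, because real coroots that are constant on $F$ are proportional.

### 2.5. Paths

A *state* is a pair $(C,\gamma)$, where $C$ is a cell of some flat and $\gamma\in\overline C$ is dominant. From a state, proceed as follows.

1. **Discard.** If some simple root $\alpha$ has the wall $\{\gamma_\alpha=0\}$ and $C$ lies below it, discard the state.
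2. **Slide.** Otherwise move $\gamma$ along the segment $[\gamma,z]$ as far as possible within $\overline C$. Call the resulting point $\gamma'$.
3. **Stop.** If $\gamma'=z$ and $z\in C$, the path ends. The orbit $O$ is then basic, and the weight of the path is
$$\mu=(z+\rho-\rho_O)|_{T_K}-\sigma_O. \tag{1}$$
4. **Fold.** Otherwise fix one floor $F\ni\gamma'$ and one point $\eta\in F$ generic near $\gamma'$. Let $x$ be the label at $\eta$. For each term $y$ of $R(x)$, counted with multiplicity, continue from the state $(C(y,\eta),\gamma')$.

Lemma 5 shows that these steps are well defined and produce a finite tree. Its branches that end in Step 3 are the *paths*.

For a parameter $(x,\gamma)$ with $\gamma$ dominant, let $\mathcal P(x,\gamma)$ be the set of paths starting from $(C(x,\gamma),\gamma)$. Finally, put
$$\mathcal P(\lambda)=\mathcal P\big((O_{\rm open},0),\ \lambda+\rho\big).$$
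Paths of non-dominant weight do not contribute to Theorem A.

### 2.6. Examples

**$SL_4\supset Sp_4$, that is, $Spin_6\supset Spin_5$.** Use orthogonal coordinates. There are three orbits $O_1,O_2,O_3$, in decreasing order of dimension, and $\theta_{O_i}$ negates the $i$-th coordinate. On every wall $\tau=0$, so we omit $\tau$. Since $e_1-e_2$ is compact for $O_3$,
$$R(O_2)=D_{e_2-e_3}O_3=O_2+O_3,\qquad R(O_1)=D_{e_1-e_2}(O_2+O_3)=O_1+O_2.$$
A path starts at $(\lambda_1+2,\lambda_2+1,\lambda_3)$. It lowers the first coordinate by a positive integer to some $a\ge\lambda_2+1$. It then lowers the second by a positive integer to some $b\ge|\lambda_3|$, and ends at $(a,b,0)$. Its weight is $(a-1,b)$. This is the interlacing law $\lambda_1\ge\mu_1\ge\lambda_2\ge\mu_2\ge|\lambda_3|$.

**$SL_3\supset SO_3$, with $\lambda=\rho$.** Use fundamental weight coordinates. On the open orbit $\theta_O=-1$, and the walls are $\gamma_1\in2\mathbb Z$, $\gamma_2\in2\mathbb Z$ and $\gamma_1+\gamma_2\in1+2\mathbb Z$. We slide from $(2,2)$ to $0$.

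- At $(\frac32,\frac32)$ we have $\tau=(\frac12,\frac12)$, and (R4) gives no new label.
- At $(\frac12,\frac12)$ we have $\tau=(\frac32,\frac32)$, and (R4) gives a label on the closed orbit. This path has spin $2$.
- At $0$, take the floor $\gamma_1=0$. Rule (R3), followed by (R1), leads to the closed orbit with spin $1$. The other branches are discarded.

Thus $8=5+3$.

**$G_2\supset SO_4$, the $7$-dimensional module.** Let $\alpha_1$ be short. On the open orbit, $\gamma=(1-t)(2,1)$ meets walls at $t=\frac15,\frac27,\frac13,\frac12,\frac47,\frac35,\frac67$ and $1$.

For $t<1$, rule (R4) gives a new label only at $t=\frac67$. It has $\theta_O=s_2$, $\chi=(-1,1)$ and $z=(\frac12,0)$, and it yields $\mathbb C^2\boxtimes\mathbb C^2$. At $t=1$ exactly one branch survives, on the closed orbit where both simple roots are noncompact. It yields the $3$-dimensional constituent.

## 3. Two lemmas on orbits

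**Lemma 1.** *Let $O$ be basic, with set $J$ of real simple roots. Let $\pi_J$ be the projection to the variety of parabolics of type $J$.*

*(a) We have $\operatorname{Inv}(O)=\Phi_J^+$, and $\overline O=\pi_J^{-1}(V)$ for a closed $K$-orbit $V$ of $\theta$-stable parabolics.*

*(b) Every orbit $O'\ne O$ in $\overline O$ has $\theta_{O'}=w\theta_O$ for an involution $1\neq w\in W_J$. The $(-1)$-eigenspace of $w$ is spanned by roots of $\Phi_J$ that are imaginary for $O'$.*

*(c) If $w=s_\delta$ with $\delta$ simple, then $c_\delta O'=O$.*

*Proof.* Let $w_J$ be the longest element of $W_J$. Then $w_J\theta_O$ sends every simple root to a positive root, so $\theta_O$ preserves $\Phi^+\setminus\Phi_J$. The parabolics in $V=\pi_J(O)$ are therefore $\theta$-stable, and $V$ is closed. The set $\overline O$ is a union of fibres of $\pi_\alpha$ for every $\alpha\in J$, hence a union of fibres of $\pi_J$. This proves (a).

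By the same saturation argument, an orbit $O'\ne O$ in $\overline O$ is non-dense in $O'(\alpha)$ for some $\alpha\in J$. Passing repeatedly to the dense orbit leads to $O$. Since $\theta_O$ commutes with $W_J$, we get $\theta_{O'}=w\theta_O$ with $w^2=1$. Here $w\ne1$, since otherwise every $\alpha\in J$ would be real for $O'$. The $(-1)$-eigenspace of an involution in a Weyl group is spanned by roots, and $\theta_{O'}$ fixes these roots. This proves (b).

In (c), $\theta_{O'}\alpha<0$ for every $\alpha\in J\setminus\{\delta\}$. The first upward step must therefore be $c_\delta$. It reaches an orbit with $w=1$, which is $O$. ∎

Let $\tilde X=G/N\to X$ be the basic $H$-torsor, and let $\tilde O$ be the preimage of $O$. We regard sections of $L_\nu$ as functions of *weight* $\nu$ on $\tilde X$.

There is a nonzero $K$-invariant function $f_\nu$ of weight $\nu$ on $\tilde O$ exactly when $\nu\in(1-\theta_O)P$. It is unique up to a scalar. Taking roots defines a multivalued function $f_\tau$ for every $\tau\in\mathfrak a_O$.

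Let $\varphi:Y\to\overline O$ be a projective equivariant resolution that is an isomorphism over $O$, with simple normal crossing boundary $\bigcup_jY_j$. Viewing $f_\tau$ as a multivalued section of $\varphi^*L_\tau$, write
$$\operatorname{div}f_\tau=\sum_ja_j(\tau)Y_j .$$
The $a_j$ are linear forms on $\mathfrak a_O$.

**Lemma 2** (compare [BB, Lemma 3.5.2]). *One can choose $Y$ so that $a_j(d_O)>0$ for all $j$.*

*Proof.* Let $d\in\mathfrak a_O$ be sufficiently divisible, with $d_\delta>0$ for all $\delta\in\operatorname{Inv}(O)$. We construct an equivariant compactification of $O$ over $X$ on which $f_d$ is regular and vanishes on the whole boundary. A log resolution of it then has the required property.

Suppose $O$ is basic, and use $\overline O$. On each fibre of $\pi_J$, the function $f_d$ is a spherical vector for the split Levi factor. It is regular by the Cartan–Helgason theorem. A boundary orbit has an imaginary root $\delta\in\Phi_J$, and $d_\delta\ne0$. Its stabilizer therefore acts nontrivially on the fibre of $L_d$, so $f_d$ vanishes there.

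Otherwise let $\alpha\in\operatorname{Inv}(O)$ be simple and complex. We have $\operatorname{Inv}(s_\alpha O)\subset s_\alpha\operatorname{Inv}(O)$, so induction gives a compactification $Y'$ for $(s_\alpha O,s_\alpha d)$. Then $Y'\times_{X_\alpha}X$ compactifies $O$. On it, $f_d$ is the product of $f_{s_\alpha d}$ and the $d_\alpha$-th power of an equation of the diagonal section. ∎

## 4. Wall-crossing on the lowest Hodge piece

### 4.1. Background and Theorem B

We use Saito's mixed Hodge modules [Sa], with complex coefficients, in the $K$-equivariant monodromic setting on $\tilde X$. This setting is described in [DV1, §2 and Appendix]. All our monodromies have finite order. Besides the usual functors and base change, we need three standard facts.

**(H1)** The irreducible equivariant local systems on the $\tilde O$ with rational twist are the connections $\mathcal O_{\tilde O}f_\tau^{-1}$, one for each label $x=(O,\tau)$. Regard each as a Hodge module, normalized so that the Hodge filtration of the associated right $\mathcal D$-module begins at $F_0$. The inclusion $j:\tilde O\to\tilde X$ is affine. Let $M_!(x)$ and $M_*(x)$ be the extensions by $j_!$ and $j_*$.

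**(H2)** In the Grothendieck group, let a one-dimensional Hodge structure of type $(p,q)$ act as $u^{-p}$. The resulting group $\mathcal G$ is free over $\mathbb Z[u^{\pm1}]$ on the classes $[M_!(x)]$. The coefficients of an object in this basis are read off from its $*$-restrictions to the orbits.

We write $x$ for $[M_!(x)]$ and $x^*$ for $[M_*(x)]$. Let $\mathcal G^+$ be the $\mathbb Z[u]$-span of the labels. The difference $x^*-x$ involves only labels $(O',\tau')$ with $O'\subset\overline O\setminus O$ and $\tau'\equiv\tau\pmod P$.

**(H3)** The functor $F_0$ is exact, and $F_{-1}M_!(x)=0$. For a parameter $(x,\gamma)$ with $\chi=\gamma+\tau$, the weight $\gamma$ parts of $F_0M_!(x)$ and $F_0M_*(x)$ are the following coherent sheaves on $X$:
$$E_!(x,\gamma)=L_\chi\otimes\varphi_*\,\omega_Y\Big(-\sum_j\lfloor a_j(\tau)\rfloor Y_j\Big),\qquad
E_*(x,\gamma)=L_\chi\otimes\varphi_*\,\omega_Y\Big(\sum_j\big(1-\lceil a_j(\tau)\rceil\big)Y_j\Big). \tag{2}$$
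This combines the normal crossing description of $j_!$ and $j_*$ with the strictness of projective direct images.

**Theorem B.** *For every parameter $(x,\gamma)$ with $\gamma$ dominant,*
$$H^0\big(X,E_!(x,\gamma)\otimes L_\rho\big)\ \cong\bigoplus_{\substack{p\in\mathcal P(x,\gamma)\\ \mu(p)\ \mathrm{dominant}}}V_K(\mu(p)).$$

For $x=(O_{\rm open},0)$ and $\gamma=\lambda+\rho$, the sheaf on the left is $\omega_X\otimes L_{\lambda+2\rho}=L_\lambda$. **So Theorem B implies Theorem A.**

In general $E_!\to E_*$ is injective, so $E_!$ is also the lowest Hodge piece of the intermediate extension. By Beilinson–Bernstein localization, the lowest Hodge piece (in the sense of [DV2]) of every irreducible $(\mathfrak g,K)$-module with rational infinitesimal character is one of the spaces in Theorem B.

### 4.2. Rank-one calculations

Fix a simple root $\alpha$. The variety $\tilde X$ is partitioned into copies $S$ of $\mathbb C^2\setminus0$, the basic affine space of the corresponding $SL_2$. Each $S$ lies over a fibre of $\pi_\alpha$ and carries an area form $\det$, compatibly with the action of $G$. A function of weight $\nu$ is homogeneous of degree $\nu_\alpha$ on $S$.

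Let $Z$ be the variety of pairs $(v,v')$ in a common $S$ with $\det(v',v)=1$. It is stable under $(v,v')\mapsto(vh,v's_\alpha(h))$ for $h\in H$. The projections $p_1,p_2:Z\to\tilde X$ are affine line bundles. Define operators on $\mathcal G$ by
$$I^!=p_{2!}\,p_1^*[1](1),\qquad I^*=p_{2*}\,p_1^*[1](1).$$

**Lemma 3.** *Let $x=(O,\tau)$ be a label.*

*(a) If $\alpha$ is non-integral, then $I^*x=I^!x$. If $\alpha$ is integral, then $I^*x=I^!x+(1-u)x$.*

*(b) Suppose $\alpha$ is a complex ascent, or is real and non-integral. Then*
$$I^!x=u^e\,s_\alpha x,\qquad I^*x^*=u^e(s_\alpha x)^*,$$
*where $e=0$ for an ascent and $e=1$ for a descent.*

*(c) In all cases, $I^*x\in\mathcal G^+$ and $I^*x\equiv D_\alpha x\pmod{u\mathcal G^+}$.*

*Proof.* (a) In local coordinates $v'=(1,0)$, the fibre of $p_2$ consists of the points $v=(t,1)=t\cdot(1,t^{-1})$. Compactify it by adding $t=\infty$. Near this section, $p_1^*M_!(x)$ is the external product of $M_!(x)$ with the Kummer system $t^{-\tau_\alpha}$. The cone of $p_{2!}\to p_{2*}$ is computed by the cohomology of that system on a punctured disc.

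This cohomology vanishes if $\tau_\alpha\notin\mathbb Z$. If $\tau_\alpha\in\mathbb Z$, then $t^{-\tau_\alpha}f_\tau(v)$ tends to $f_\tau(v')$. So the module extends across the section with restriction $M_!(x)$. The cone then has class $(-u)(1-u^{-1})x=(1-u)x$.

For the other parts we use base change. The stalk of $I^!M_!(x)$ at $v'\in\tilde O'$ is computed by $H_c^\bullet(U,f_\tau^{-1})$, where
$$U=p_2^{-1}(v')\cap p_1^{-1}(\tilde O)\subset\mathbb A^1 .$$
Its contribution to the coefficients of $I^!x$ carries the factor $(-u)^k$, where $k=\dim O+1-\dim O'$.

(b) For a complex ascent, $p_2$ maps $p_1^{-1}(\tilde O)$ isomorphically onto the preimage of $s_\alpha O$. It carries $f_\tau$ to an invariant function of weight $s_\alpha\tau$. Both formulas follow.

Now let $\alpha$ be real. On $S$ there is a nondegenerate quadratic form $q$ whose isotropic lines are the two points of the fibre outside $O$. A subgroup of $K$ acts on $S$ as $SO(q)$. Hence $f_\tau|_S$ is a multiple of $q^c$, where $c=\tau_\alpha/2$.

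For $v'\in\tilde O$, translate the coordinate $t$ so that
$$q(v)/q(v')=t^2+\kappa(v').$$
The function $\kappa$ is a $K$-invariant unit on $\tilde O$. The torus $H$ rescales $t$ by a root $\pm\alpha$, and $\kappa$ has degree $-4$ on $S$. So $\kappa$ has weight $-2\alpha$.

Assume $2c\notin\mathbb Z$, and choose the representative $\tau$ with $0<c<1$. If $v'$ is isotropic, then $U=\mathbb G_m$ with nontrivial monodromy, and the stalk vanishes.

If $v'\in\tilde O$, then $U$ is a sphere with three punctures, all with nontrivial monodromy. So $H^1_c=H^1$ is one-dimensional and pure of weight one, and the other cohomology vanishes. It is spanned by the class of $f_\tau(v)^{-1}dt$, whose periods are Beta integrals times
$$f_\tau(v')^{-1}\kappa(v')^{\frac12-c}=\text{const}\cdot f_{s_\alpha\tau+\alpha}(v')^{-1}.$$
The resulting label is therefore $s_\alpha x$.

The $(1,0)$-part of $H^1$ consists of the square-integrable holomorphic forms $g(t)(t^2+\kappa)^{-c}dt$ [DM, §2]. A nonzero one exists exactly when $c>\frac12$, that is, when $\alpha$ is an ascent. Since $k=1$, the coefficient is $1$ for an ascent and $u$ for a descent.

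Apply the same stalk computation to $(O,-\tau)$ and dualize. This shows that $I^*M_*(x)$ is the $*$-extension of its restriction to $\tilde O$. The second formula follows because $H^1=H^1_c$.

(c) The variety $p_1^{-1}(\tilde O)$ is irreducible. Hence $\dim U\le k$, with equality only when $O'$ is the dense orbit of $O(\alpha)$. The Hodge degrees of $H^\bullet_c(U,f_\tau^{-1})$ are at most $\dim U$. Thus $I^!x\in\mathcal G^+$, and modulo $u$ only the dense orbit contributes. The cases not covered by (b) are as follows.

- *Integral descent.* The set $U$ is $\mathbb A^1$ minus at most two points, and the local system on it is trivial. The group $H_c^1$ has type $(0,0)$ and contributes a multiple of $u$. The group $H^2_c$ contributes $-x$; the label is identified at $t=\infty$ as in (a). So $I^!x\equiv-x$.
- *Non-integral complex descent.* Here $U=\mathbb G_m$ with nontrivial monodromy, so $I^!x\equiv0$.
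- *Integral real ascent.* Here $U\cup\{\infty\}\cong\mathbb G_m$ with monodromy $-1$. The only cohomology of $U$ is the stalk at $\infty$, in degree one and of type $(0,0)$. So $I^!x\equiv0$.
- *Noncompact imaginary.* Here $\tau_\alpha=0$, so $f_\tau$ extends over $O(\alpha)$ and is constant on each $S$. Over the preimage of $c_\alpha O$, the isotropic points $t=\pm\sqrt{-\kappa}$ form a double cover, whose sign local system has label $(c_\alpha O,\alpha)$. If both points lie over $O$, the cover is connected, and $I^!x\equiv(c_\alpha O,\tau)+(c_\alpha O,\tau+\alpha)$ with distinct labels. Otherwise the cover splits, the two labels coincide, and $I^!x\equiv(c_\alpha O,\tau)$.

Adding the correction from (a) gives the table defining $D_\alpha$. ∎

### 4.3. The positive wall-crossing formula

**Proposition 4.** *If $x$ is mild, then $x^*\in\mathcal G^+$ and $x^*\equiv R(x)\pmod{u\mathcal G^+}$. Consequently, in the Grothendieck group of $K$-equivariant coherent sheaves,*
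$$[E_*(x,\gamma)]=\sum_{y\in R(x)}[E_!(y,\gamma)]. \tag{3}$$

*Proof.* We follow the recursion defining $R$. In case (R1), $\alpha$ is a complex ascent of $s_\alpha x$. Lemma 3(b) gives $x^*=I^*(s_\alpha x)^*$, and the claim follows from Lemma 3(c) by induction.

Let $O$ be basic, and write $x^*=x+\sum_y m_y\,y$. Every $y$ that occurs has the same integral roots as $x$, and its imaginary roots are integral. By Lemma 1(b), the sum is empty if $x$ has no integral real root. Otherwise let $\delta$ be the unique positive integral real root. Lemma 1(b) then shows that every $y$ has involution $s_\delta\theta_O$. We use induction on the height of $\delta$, whether or not $\delta$ is active.

Suppose $\delta$ is simple. By Lemma 1(c), the $m_y$ can be computed over the smooth variety $O(\delta)$. There the boundary is a smooth divisor, with local monodromy $(-1)^{\tau_\delta}$.

- If $\tau_\delta$ is odd, the two extensions agree, and $x^*=x$.
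- If $\tau_\delta$ is even, take $\tau_\delta=0$. The local system extends across the divisor, and the two standard exact sequences give $x^*=x+(1-u)\sum_{O'}(O',\tau)$.

These agree with (R2) and (R3).

Suppose $\delta$ is not simple, and choose a simple root $\alpha$ with $\delta_\alpha>0$. It is non-integral, and $s_\delta\theta_O\alpha=-s_\delta\alpha>0$. So $\alpha$ is a complex ascent of every $y$. Applying $I^*$ and using Lemma 3(a),(b), we get
$$\sum_ym_y\,s_\alpha y=u^e\big((s_\alpha x)^*-s_\alpha x\big).$$
The positive integral real root of $s_\alpha x$ is $s_\alpha\delta$. It has smaller height, and it is active exactly when $\delta$ is. Induction gives (R2) or (R4).

Finally, $F_0$ is exact and vanishes on $u\mathcal G^+$ by (H3). This gives (3). ∎

We record three properties of $R$. Let $W(x)$ be the group generated by the reflections in the integral roots of $x=(O,\tau)$.

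**(P1)** $R(x)$ is $x$ plus labels $(O',\tau')$ with $\dim O'<\dim O$ and $\tau'\equiv\tau\pmod P$. This follows from (H2).

**(P2)** Every term of $R(x)$ has $\theta_{O'}\in W(x)\theta_O$. For basic $O$ this was shown in the proof. In (R1), a non-integral step conjugates everything by $s_\alpha$. An integral step multiplies involutions on the left or right by $s_\alpha\in W(x)$, and $\theta_O$ normalizes $W(x)$.

**(P3)** If $x$ has no active root, then $R(x)=x$. Indeed, in (R1) the root $\alpha$ is then non-integral and $s_\alpha x$ has no active root. So $R(x)=D_\alpha s_\alpha x=x$.

## 5. Proof of Theorem B

**Lemma 5.** *The procedure of §2.5 is well defined and terminates.*

*Proof.* Let $(C,\gamma)$ be a state that is not discarded.

*The point $\gamma'$ is dominant.* Let $\alpha$ be simple. If $\alpha$ is real or $\theta_O\alpha>0$, then $z_\alpha=\frac12(\gamma_\alpha+\gamma_{\theta_O\alpha})\ge0$, and hence $\gamma'_\alpha\ge0$. Otherwise $\{\gamma_\alpha=0\}$ is a wall of $\alpha$, and $C$ lies above it.

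*In Step 3, the orbit is basic.* If $z$ is dominant, then $z_\delta=z_{\theta_O\delta}$ forces $z_\delta=0$ for all $\delta\in\operatorname{Inv}(O)$. A complex root in $\operatorname{Inv}(O)$ would thus give a wall through $z$.

*In Step 4, a floor through $\gamma'$ exists.* We first show that $C$ lies above some wall through $\gamma'$.

If $\gamma'\ne z$, the segment leaves $\overline C$ by crossing a wall of some root $\delta$ transversally. Since
$$(\gamma'-z)_\delta=\tfrac12\big(\gamma'_\delta+\gamma'_{-\theta_O\delta}\big)\ge0,$$
it crosses from above.

If $\gamma'=z\notin C$, then $z$ lies on a wall $\{\gamma_\alpha=0\}$ of a simple root. This is clear if $O$ is not basic. If $O$ is basic, then $(\chi-\rho_O)_\delta$ is odd for some $\delta\in\Phi_J$, hence for some $\delta\in J$. The cell lies above this wall because the state was not discarded.

If no floor contained $\gamma'$, then $\gamma'-\varepsilon d_O$ would lie in $C$. So $C$ would lie below every wall through $\gamma'$, a contradiction.

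*The new pairs are states.* By genericity, $\gamma'-\eta\in\mathfrak a_O$ is fixed by $W(x)$. By (P1) and (P2), each $(y,\eta)$ is a parameter whose flat contains $[\gamma',\eta]$. All points of $(\gamma',\eta]$ have the same position relative to the walls of that flat. Therefore $\gamma'$ lies in the closure of $C(y,\eta)$.

*Termination.* By (P1), each term $y\ne x$ lowers the dimension of the orbit. The term $y=x$ stays in the same flat and crosses one wall $\{\gamma_\delta=n\}$ downwards, with $n=\gamma'_\delta\ge0$. A cell lies above only finitely many walls with $n\geq0$. ∎

For a flat $(O,\chi)$, fix a representative $\chi\in P$. Write $E_!(\gamma)$ and $E_*(\gamma)$ for the sheaves (2) with $\tau=\chi-\gamma$. All of them are subsheaves of the direct image of $\omega_O\otimes L_\chi$. By Lemma 2, for small $\varepsilon>0$,
$$E_!(\gamma)=E_!(\gamma-\varepsilon d_O),\qquad E_*(\gamma)=E_!(\gamma+\varepsilon d_O). \tag{4}$$

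**Lemma 6.** *Let $\Omega$ be an open convex subset of a flat. Suppose $R(x)=x$ for every mild label at a point of $\Omega$. Then $E_!(\gamma)$ is constant on $\Omega$. In particular, it is constant on every cell.*

*Proof.* By (2), $E_!$ is constant on each chamber of the locally finite arrangement $a_j(\chi-\gamma)\in\mathbb Z$. By (4), it suffices to compare two adjacent chambers meeting $\Omega$.

A generic point $\gamma\in\Omega$ of their common facet has a mild label. By (4), the sheaves on the two sides are $E_!(\gamma)\subset E_*(\gamma)$. By (3) they have the same Hilbert polynomial, so they are equal. The last assertion follows from (P3). ∎

For a cell $C$, define a virtual $K$-module
$$b(C)=\sum_i(-1)^i\big[H^i(X,E_!(\gamma)\otimes L_\rho)\big],\qquad\gamma\in C .$$

Suppose $\gamma+\rho$ is strictly dominant. The line bundle $\varphi^*L_{\chi+\rho}(-\sum\lfloor a_j(\tau)\rfloor Y_j)$ is numerically equivalent to the nef and big class $\varphi^*L_{\gamma+\rho}$ plus a fractional normal crossing divisor. The Kawamata–Viehweg theorem and its local form [La, §§9.1, 9.4] give
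$$H^i(X,E_!(\gamma)\otimes L_\rho)=0\qquad(i>0). \tag{5}$$

**Lemma 7.** *If a state with cell $C$ is discarded, then $b(C)=0$.*

*Proof.* Let $C$ lie below the wall $\{\gamma_\alpha=0\}$ of the simple root $\alpha$. The dominant point of the state lies on this wall. Near it, choose $\gamma\in C$ with $-1<\gamma_\alpha<0$ and $\gamma+\rho$ strictly dominant. By (5), it suffices to show that $H^0$ vanishes.

On the smooth open subset $O(\alpha)\subset\overline O$, the sheaf $E_!(\gamma)\otimes L_\rho$ is a line bundle. We compute its degree on a fibre of $\pi_\alpha$.

- If $\alpha$ is complex, $f_\tau$ has order $\tau_\alpha$ at the single boundary point. The degree is $-1+\chi_\alpha-\lfloor\tau_\alpha\rfloor=-1$.
- If $\alpha$ is real, the wall condition says that $\chi_\alpha$ is even. The function $f_\tau$ has order $\tau_\alpha/2$ at both boundary points. The degree is $-1+\chi_\alpha-2\lfloor\tau_\alpha/2\rfloor=-1$.

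So every global section vanishes on $O$, and hence is zero. ∎

**Lemma 8.** *Suppose a path ends in the cell $C$ with weight $\mu$. Then $b(C)=[V_K(\mu)]$ if $\mu$ is dominant, and $b(C)=0$ otherwise.*

*Proof.* The orbit $O$ is basic, so $\overline O=\pi_J^{-1}(V)$ is smooth. Since $z$ lies on no wall, $\chi_\alpha$ is odd for each $\alpha\in J$. By adding multiples of the $(1-\theta_O)\varpi_\alpha$, where $\varpi_\alpha$ is the fundamental weight, we may assume $\chi_\alpha=1$ for all $\alpha\in J$.

Consider the convex set
$$\Omega=\{\gamma:\ 0<(\chi-\gamma)_\alpha<1\text{ for all }\alpha\in J\}.$$
On $\Omega$, every $\alpha\in J$ is a non-integral descent. So (R2) and (R4) give $R(x)=x$ for all mild labels there, and Lemma 6 applies.

The set $\Omega$ contains $\chi-\varepsilon d_O$. At that point all $\lfloor a_j(\tau)\rfloor$ vanish, so $E_!=\omega_{\overline O}\otimes L_\chi$. The set $\Omega$ also meets $C$, because $z\in\overline\Omega\cap C$. Hence
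$$E_!(z)\otimes L_\rho=\omega_{\overline O}\otimes L_{\chi+\rho}=\pi_J^*\big(\omega_V\otimes L_{\chi+\rho-2\rho_O}\big).$$

The line bundle in parentheses lives on the flag variety $V=K/(K\cap Q)$. Its weight is $(\chi+\rho-2\rho_O)|_{T_K}-\sigma_O$. The difference $\chi-\rho_O-z$ is orthogonal to $J$ and is negated by $\theta_O$, so it restricts to zero on $T_K$. The weight is therefore $\mu$, as defined in (1).

Higher cohomology vanishes by (5), and the Borel–Weil theorem computes $H^0$. ∎

*Proof of Theorem B.* In Step 4, the cell $C$ contains $\eta+\varepsilon d_O$. By (3) and (4),
$$b(C)=\sum_{y\in R(x)}b\big(C(y,\eta)\big).$$
Thus $b$ at each internal vertex of the tree is the sum of its values at the children. The tree is finite by Lemma 5, so the value at the root is the sum of the values at the leaves.

By (4) and (5), the value at the root is $[H^0(X,E_!(x,\gamma)\otimes L_\rho)]$. By Lemma 7, discarded leaves contribute zero. By Lemma 8, a path $p$ contributes $[V_K(\mu(p))]$ if $\mu(p)$ is dominant, and zero otherwise. This proves Theorem B, and with it Theorem A. ∎
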